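\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathbf m}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Id}{\operatorname{Id}}

\title{Prescribing the spectrum of the Witten and\\ Hodge--de~Rham Laplacians in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\small
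\textsc{Résumé.---}
En dimension au moins~3, le volume d'une variété fermée orientable et les premières valeurs propres du laplacien de Witten peuvent être choisis librement, avec multiplicité et dans tous les degrés à la fois. Pour le laplacien de Hodge--de~Rham, les seules contraintes sont celles qu'impose la dualité de Hodge.

\medskip
\textsc{Abstract.---}
In dimension at least~3, the volume of a closed orientable manifold and the first eigenvalues of the Witten Laplacian can be chosen freely, with multiplicities and in all degrees at once. For the Hodge--de~Rham Laplacian, the only constraints are those imposed by Hodge duality. This answers two questions of Jammes on multiplicities and settles Tanno's problem for 1-forms.

\medskip
Keywords: Witten Laplacian, Hodge Laplacian, multiplicity of eigenvalues, homogenization, linking numbers.

\medskip
MSC2020: 58J50, 35B27.}

\section{Introduction}
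On a closed surface, the multiplicity of the $k$-th eigenvalue of a Schr\"odinger operator is bounded in terms of $k$ and the topology (S.~Y.~Cheng \cite{ch76}). In dimension $n\geq3$, Y.~Colin de Verdi\`ere \cite{cdv86,cdv87} proved that the first eigenvalues of the Laplacian on functions are arbitrary, multiplicities included, and J.~Lohkamp \cite{lo96} showed that the volume can be fixed as well.

For differential forms the picture has remained incomplete. P.~Gu\'erini \cite{gu04} prescribed simple eigenvalues of the Hodge--de~Rham Laplacian, and P.~Jammes \cite{ja09} constructed double ones. In \cite{ja11}, Jammes obtained arbitrary multiplicities on coexact $p$-forms for $n\geq6$ and $1\leq p\leq\frac{n-3}2$, except for the first eigenvalue in degree~1. He asked whether that eigenvalue, and those of degree $[\frac{n-1}2]$, can have arbitrarily large multiplicity, and whether a bound of Cheng's type holds for 1-forms in dimension~3. For the Witten Laplacian, he prescribed in \cite{ja12} the volume and the first eigenvalues for $n\geq4$ and $p\geq1$. In dimension~3 that paper reaches only a multiplicity that depends on the topology.

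The volume raises a separate difficulty. Among metrics of volume~1, the first positive eigenvalue is unbounded on functions \cite{cd94} and on $p$-forms for $2\leq p\leq n-2$ \cite{gp95}. The case of 1-forms goes back to S.~Tanno \cite{ta83} and is recorded as open in \cite{at24}. It requires large eigenvalues on functions and on coexact 1-forms simultaneously.

The aim of this article is to remove these restrictions. Given a metric $g$ and a function $\varphi$, put $\tilde d=e^{-\varphi}d\,e^{\varphi}$ and let $\tilde\delta$ be its adjoint. The Witten Laplacian is $\tilde d\tilde\delta+\tilde\delta\tilde d$. Its nonzero spectrum is determined by its eigenvalues on the $p$-forms in the image of $\tilde\delta$,
\begin{equation}
0<\tilde\mu_{p,1}(M,g,\varphi)\leq\tilde\mu_{p,2}(M,g,\varphi)\leq\dots,\qquad 0\leq p\leq n-1.
\end{equation}
We write $\mu_{p,k}(M,g)=\tilde\mu_{p,k}(M,g,0)$ for the Hodge--de~Rham eigenvalues.

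\begin{theo}\label{th1}
Let $M$ be a closed connected orientable manifold of dimension $n\geq3$. Let $V>0$, $N\geq1$, and let $0<a_{p,1}\leq\dots\leq a_{p,N}$ be given for each $0\leq p\leq n-1$. There are a smooth metric $g$ and a smooth function $\varphi$ such that
\begin{itemize}
\item $\tilde\mu_{p,k}(M,g,\varphi)=a_{p,k}$ for $0\leq p\leq n-1$ and $1\leq k\leq N$;
\item $\Vol(M,g)=V$.
\end{itemize}
\end{theo}

When $\varphi=0$, Hodge duality imposes two constraints. First, $\mu_{p,k}=\mu_{n-1-p,k}$. Second, if $n=2m+1$ with $m$ even, the operator $*d$ is skew-adjoint on coexact $m$-forms, so that all multiplicities in degree $m$ are even (see \cite{gh16} for $n=5$). There are no others.

\begin{theo}\label{th2}
Let $M$, $V$, $N$ be as above, and let $0<a_{p,1}\leq\dots\leq a_{p,N}$ be given for each $0\leq p\leq\frac{n-1}2$. If $n=2m+1$ with $m$ even, assume that $a_{m,2k-1}=a_{m,2k}$ whenever $2k\leq N$. There is a smooth metric $g$ such that
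\begin{itemize}
\item $\mu_{p,k}(M,g)=a_{p,k}$ for $0\leq p\leq\frac{n-1}2$ and $1\leq k\leq N$;
\item $\Vol(M,g)=V$.
\end{itemize}
If $n=2m+1$ with $m$ odd, the signs of the $N$ corresponding eigenvalues $\pm\sqrt{a_{m,k}}$ of the curl operator $*d$ can also be prescribed.
\end{theo}

This answers both questions of \cite{ja11}. In particular, $\mu_{1,1}$ can have any multiplicity on any closed orientable 3-manifold. Taking all the $a_{p,k}$ large settles Tanno's problem:

\begin{cor}
Every closed connected orientable manifold of dimension $n\geq3$ carries metrics of volume~$1$ whose first positive Hodge--de~Rham eigenvalue is arbitrarily large in all degrees simultaneously.
\end{cor}

On a manifold with boundary we use the absolute boundary condition.

\begin{theo}\label{th3}
Let $M$ be compact, connected and orientable, with nonempty boundary. If $n\geq4$, the conclusion of Theorem~\ref{th1} holds provided that $a_{n-1,1}<a_{n-1,2}$ (when $N\geq2$). If $n=3$, it holds for the degrees $p=0,1$.
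\end{theo}

\begin{rem}
Cheng's bound excludes $n=2$ from Theorems~\ref{th1} and~\ref{th2}. The strict inequality in Theorem~\ref{th3} is necessary, although it is absent from the statement in \cite{ja12}: $\tilde\mu_{n-1,1}$ is the first Dirichlet eigenvalue of a Schr\"odinger operator, so it is simple. We do not treat degree~2 on 3-manifolds with boundary.
\end{rem}

Several ingredients are borrowed. The stability argument and the use of complete graphs are Colin de Verdi\`ere's \cite{cdv87,cdv88}. Shrinking the complement of a domain comes from \cite{cdv86,ja11}. The view of the Witten Laplacian as a decoupling of metric and measure, and the induction through $S^{n-1}\times[0,\delta]$, come from \cite{ja12}. The averaging rule for laminates is that of Murat and Tartar \cite{mt97}. The relation between helicity and linking is due to Moffatt and Arnold \cite{mo69,ar86}, and its dependence on an embedding is studied in \cite{cp10}.

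Section~\ref{s:hodge} expresses the spectrum through the linking form. Section~\ref{s:lam} shows that laminated metrics decouple the norms of all the components of a form. In Section~\ref{s:link} we make the spectrum converge to that of a linking matrix. Section~\ref{s:res} provides the volume, by thickening an expander graph and randomizing its linking numbers. The theorems are proved in Section~\ref{s:mult}, and three lemmas on matrices are given in the appendix.

\section{Hodge theory with weights}\label{s:hodge}
\subsection{Weights}
From now on $M$ is compact, connected and oriented, possibly with boundary, and $n\geq3$. Forms have $L^2$ coefficients, $d$ is taken in the sense of distributions, and $\|\cdot\|$ refers to a smooth reference metric. We use two standard facts \cite[ch.~5, \S9]{ta96}: $L^2$ forms compute absolute and relative cohomology, and an exact form $\omega$ has a primitive, linear in $\omega$, of $H^1$ norm at most $C\|\omega\|$.

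A \emph{weight} $w$ is a measurable field of density-valued scalar products on each $\Lambda^kT^*M$, uniformly equivalent to those of the reference metric. It defines norms $\|\cdot\|_w$. The \emph{dual weight} $w^*$ is defined by duality for the wedge product, and $w$ is \emph{self-dual} if $w=w^*$. A pair $(g,\varphi)$ defines the weight $|\cdot|_g^2e^{-2\varphi}dv_g$, whose dual is the weight of $(g,-\varphi)$.

We call $w$ \emph{diagonal} if $M$ is, up to a null set, a finite disjoint union of open sets with the following property. Each carries a measurable coframe $(e^1,\dots,e^n)$, bounded and with bounded inverse, such that $e^1=df$ for a smooth function $f$ and
\[
w\Big(\sum_I\omega_Ie^I\Big)=\sum_Iw_I\,\omega_I^2\;|e^1\wedge\dots\wedge e^n|.
\]
Then $w^*_I=1/w_{I^c}$. For instance, multiplying the weight of a smooth metric by one positive function in each degree gives a diagonal weight. We set
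\[
V(w)=\int_M\sqrt{w_\emptyset w^*_\emptyset}\;|e^1\wedge\dots\wedge e^n|,
\]
which is $\Vol(M,g)$ for the weight of $(g,\varphi)$.

All weights will depend on a parameter $s$ in a compact set $\mathcal P$, continuously in $L^\infty$. For a diagonal family the coframes do not depend on $s$. We usually omit $s$ from the notation, and all estimates are uniform in $s$.

\subsection{Characterization of the spectrum}
Let $\X^k$ be the space of exact $L^2$ $k$-forms, and let $\X^k_0\subset\X^k$ be the closure of the differentials of smooth forms supported in the interior. The two spaces coincide if $M$ is closed. A closed form of degree $1\leq k\leq n-1$ with compact support in an open ball has a primitive with compact support in that ball, so it lies in $\X^k_0$. The \emph{linking form} is
\[
L_p:\X^{p+1}\times\X_0^{n-p}\to\R,\qquad L_p(d\theta,\eta)=\int_M\theta\wedge\eta .
\]
It is compact by Rellich's theorem, and it does not depend on any metric. We always measure its first argument with $w$ and its second with $w^*$. If $M$ is closed, Stokes' formula gives
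\begin{equation}\label{sym}
L_p(\omega,\eta)=(-1)^{(p+1)(n-p)}L_{n-1-p}(\eta,\omega).
\end{equation}

\begin{prop}\label{char}
For the weight of a smooth pair $(g,\varphi)$, the singular values of $L_p$ are the numbers $\tilde\mu_{p,k}^{-1/2}$. If $M$ is closed, $\varphi=0$ and $n=2m+1$ with $m$ odd, the eigenvalues of the symmetric form $L_m$ are the inverses of the nonzero eigenvalues of $*d$.
\end{prop}
\begin{proof}
The annihilator of $\X_0^{n-p}$ is the space of closed $p$-forms. Hence, for any weight,
\begin{equation}\label{prim}
\sup_{\eta}\frac{L_p(\omega,\eta)}{\|\eta\|_{w^*}}=\inf_{d\theta=\omega}\|\theta\|_w .
\end{equation}
By Dodziuk's principle \cite{do82}, in the form given in \cite[\S2.4]{ja12}, the $\tilde\mu_{p,k}$ are the eigenvalues of $\|\omega\|_w^2$ on $\X^{p+1}$ relative to the square of the right-hand side. This gives the first claim. If $*d\theta=\lambda\theta$ with $\lambda\neq0$, then $L_m(d\theta,\eta)=\lambda^{-1}\langle d\theta,\eta\rangle$, which gives the second.
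\end{proof}

\subsection{Finite-dimensional models}
A \emph{marking} in degree $p$ consists of bounded linear maps $A:\X^{p+1}\to\R^N$ and $B:\X_0^{n-p}\to\R^N$ and an orthogonal matrix $J$, all independent of $s$. Let $G=AA^*$ and $G'=BB^*$ be the Gram matrices, the adjoints being taken for $w$ and $w^*$ respectively. Write $A^TJB$ for the bilinear form $A(\omega)^TJB(\eta)$.

\begin{defi}
Let $\m$ be a matrix depending continuously on $s$. The family $w$ is an \emph{$\eps$-model of $\m$ in degree $p$} if, for some marking and all $s$,
\[
\|L_p-A^TJB\|<\eps\qquad\text{and}\qquad\|G^{1/2}JG'^{1/2}-\m\|<\eps .
\]
\end{defi}

We write $w^j\to w$ if the $w^j$ are uniformly equivalent to $w$, the $w^j$-norm of every bounded linear form on $\X^k$ or $\X_0^k$ tends to its $w$-norm, and the same holds for the dual weights.

\begin{lem}\label{open}
Suppose that $w^j\to w$ for each $s$ and that the families $w^j$ are equicontinuous in $s$. If $w$ is an $\eps$-model of $\m$, then so is $w^j$ for large $j$, with the same marking.
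\end{lem}
\begin{proof}
Gram matrices converge, by polarization. The norm of a form of finite rank is a continuous function of two Gram matrices, so it converges too. By approximation, so does the norm of the compact form $L_p-A^TJB$. Equicontinuity makes the convergence uniform on $\mathcal P$.
\end{proof}

For functions we need a more concrete notion. Let $\one=(1,\dots,1)\in\R^{N+1}$. A \emph{graph form} is a quadratic form
\[
\E(x)=\sum_{0\leq i<j\leq N}\gamma_{ij}(x_i-x_j)^2\qquad\text{with all }\gamma_{ij}>0.
\]
We regard it as a positive definite matrix on $\one^\perp\simeq\R^N$. Graph forms make up an open set of such matrices. Let $\nu>0$ and $\E$ depend continuously on $s$.

\begin{defi}
The family $w$ has \emph{type $(\nu,\E)$ up to $\eps$} if there are bounded linear maps $\Psi:\R^{N+1}\to\mathrm{Lip}(M)$ and $\pi:H^1(M)\to\R^{N+1}$, independent of $s$, with $\Psi\one=1$ and $\pi\Psi=\Id$, such that
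\begin{itemize}
\item[(T1)] $(1+\eps)^{-1}\nu|x|^2\leq\|\Psi x\|_w^2\leq(1+\eps)\nu|x|^2$;
\item[(T2)] $\|d\Psi x\|_w^2\leq(1+\eps)\nu\E(x)$ and $\nu\E(\pi u)\leq(1+\eps)\|du\|_w^2$;
\item[(T3)] $\|u-\Psi\pi u\|_w\leq\eps\|du\|_w$.
\end{itemize}
\end{defi}

\begin{lem}\label{deg0}
Such a family is an $O(\eps)$-model of $\E^{-1/2}$ in degree $0$, with $J=\Id$. If $M$ is closed and $w^*$ has type $(\nu,\E')$ up to $\eps$, then $w$ is an $O(\eps)$-model of $\E'^{-1/2}$ in degree $n-1$.
\end{lem}
\begin{proof}
The space $\X_0^n$ consists of the $n$-forms of integral zero. Let $A(du)$ be the projection of $\pi u$ on $\one^\perp$, and define $B(\eta)\in\one^\perp$ by $\langle x,B(\eta)\rangle=\int(\Psi x)\eta$. Then
\[
(L_0-A^TB)(du,\eta)=\int(u-\Psi\pi u)\eta,
\]
and this form has norm at most $\eps$ by (T3). For $x\in\one^\perp$, (T2) and (T1) give
\begin{align*}
x^TG^{-1}x&=\min_{A(du)=x}\|du\|_w^2=(1+O(\eps))\,\nu\E(x),\\
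x^TG'x&=\min_{c\in\R}\|\Psi(x-c\one)\|_w^2=(1+O(\eps))\,\nu|x|^2 .
\end{align*}
This proves the first claim. The second follows by \eqref{sym}.
\end{proof}

\section{Convergence of laminated metrics}\label{s:lam}
A diagonal weight has $2^n$ independent coefficients, far more than a metric. The next theorem shows that we may nevertheless use all of them.

\begin{theo}\label{lam}
Let $w$ be a diagonal family which is an $\eps$-model of matrices $\m_p$ in certain degrees $p$. There is a continuous family of smooth pairs $(g,\varphi)$ which is an $\eps$-model of the same matrices, with the same markings, and satisfies $|\Vol(M,g)-V(w)|<\eps$. If $w$ is self-dual, one can take $\varphi=0$.
\end{theo}
\begin{proof}
\emph{Step 1: the layers.} We work on one of the open sets where $w$ is diagonal. Identify each $I\subset\{2,\dots,n\}$ with the vector $\sigma(I)\in\{\pm1\}^{n-1}$ whose entries $-1$ are at the elements of $I$. For $\tau>0$, consider the matrix
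\[
K_{I\sigma}=\exp\big(\tau(\sigma(I)\cdot\sigma-n+1)\big),\qquad\sigma\in\{\pm1\}^{n-1}.
\]
It tends to the identity as $\tau\to\infty$. For large $\tau$, the linear systems
\begin{equation}\label{layers}
\sum_\sigma K_{I\sigma}t_\sigma=w_I,\qquad\sum_\sigma K_{I\sigma}t^*_\sigma=w^*_I\qquad(1\notin I)
\end{equation}
therefore have solutions bounded above and below by positive constants. Define $g_\sigma=\sum_ib_i^2(e^i)^2$ and $\varphi_\sigma$ by
\[
b_i=e^{\tau\sigma_i}\ \ (i\geq2),\qquad b_1=2^{n-1}e^{-\tau(n-1)}\sqrt{t_\sigma t^*_\sigma},\qquad e^{4\varphi_\sigma}=t^*_\sigma/t_\sigma .
\]
If $w=w^*$, then $\varphi_\sigma=0$. For $1\notin I$, the weight $w^\sigma$ of this pair satisfies
\[
w^\sigma_I=2^{n-1}K_{I\sigma}t_\sigma,\qquad(w^\sigma)^*_I=2^{n-1}K_{I\sigma}t^*_\sigma.
\]
Denoting the mean over $\sigma$ by brackets, \eqref{layers} becomes
\begin{equation}\label{means}
\langle w^\sigma_I\rangle=w_I\quad(1\notin I),\qquad\langle1/w^\sigma_I\rangle=1/w_I\quad(1\in I).
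\end{equation}
The same relations hold for the dual weights. The mean volume density is $\sum_\sigma K_{\emptyset\sigma}\sqrt{t_\sigma t_\sigma^*}$, which tends uniformly to $\sqrt{w_\emptyset w_\emptyset^*}$ as $\tau\to\infty$. Fix $\tau$ so that the integrals over $M$ differ by less than $\eps/2$.

\emph{Step 2: lamination.} Cut $\R/\Z$ into $2^{n-1}$ equal intervals, with indicator functions $\chi_\sigma$. Let $(g^j,\varphi^j)$ be equal to $(g_\sigma,\varphi_\sigma)$ where $\chi_\sigma(jf)=1$, and let $w^j$ be its weight. We claim that $w^j\to w$.

Suppose that closed forms $\xi_j$ converge weakly to $\xi$. If $H$ is a periodic primitive of $\chi_\sigma-2^{1-n}$, then
\[
(\chi_\sigma(jf)-2^{1-n})\,df\wedge\xi_j=j^{-1}d\big(H(jf)\xi_j\big).
\]
This is bounded in $L^2$ and tends to $0$ as a distribution, hence weakly. Consequently
\begin{equation}\label{divcurl}
\chi_\sigma(jf)\,\xi_{j,I}\rightharpoonup2^{1-n}\xi_I\qquad(1\notin I).
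\end{equation}
Taking $\xi_j=1$ shows that $\chi_\sigma(jf)\rightharpoonup2^{1-n}$. So the volumes converge to the integral of the mean density, and \eqref{divcurl} remains true if a fixed $L^2$ form is added to $\xi_j$.

Now let $\X$ be $\X^k$ or $\X^k_0$, and write a linear form on $\X$ as $\xi\mapsto\int F\wedge\xi$. Let $\omega_j\in\X$ represent it for $w^j$. Define $\zeta_j$ by $\langle\omega_j,\xi\rangle_{w^j}=\int\zeta_j\wedge\xi$ for all $L^2$ forms $\xi$, so that
\[
\zeta_{j,I^c}=\pm w^j_I\,\omega_{j,I}.
\]
The forms $\omega_j$ and $\zeta_j-F$ are closed and bounded. Let $(\omega,\zeta)$ be a weak limit of a subsequence of $(\omega_j,\zeta_j)$. Apply \eqref{divcurl} to $\omega_{j,I}$ if $1\notin I$, and to $\zeta_{j,I^c}$ if $1\in I$. By \eqref{means}, both cases give $\zeta_{I^c}=\pm w_I\omega_I$. Thus $\omega$ represents the linear form for $w$, and the squared norms $\int F\wedge\omega_j$ converge to $\int F\wedge\omega$. The dual weights are treated in the same way, which proves the claim.

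The families $w^j$ are equicontinuous in $s$, so Lemma~\ref{open} applies. Fix a large $j$.

\emph{Step 3: smoothing.} Mollify $g^j$ and $\varphi^j$ in charts, using a partition of unity. The resulting smooth pairs are equicontinuous in $s$, and they converge boundedly almost everywhere to $(g^j,\varphi^j)$. The uniformly positive operators that define their scalar products on $\X$ converge strongly, hence so do their inverses. Lemma~\ref{open} applies again, and the volumes converge.
\end{proof}

\section{Convergence of the spectrum to that of a link}\label{s:link}
Our weights will have two parts. A link produces the eigenvalues in the degrees $1\leq p\leq n-2$. A domain called a reservoir carries the volume and the eigenvalues in degrees $0$ and $n-1$.

\subsection{Links and reservoirs}
A \emph{link} is a finite family of disjoint tubes $\Theta_\iota\simeq S^{q_\iota}\times D^{n-q_\iota}$ in an open ball, with $1\leq q_\iota\leq n-2$. On each tube we take the reference metric to be a product of two factors of volume~1, with volume forms $\vol_S^\iota$ and $\vol_D^\iota$. For $f\in L^2(D^{n-q_\iota})$, the form $f\vol_D^\iota$, extended by zero, is closed. When $q_\iota=n-1-p$ and $q_\kappa=p$, put $\ell_{\iota\kappa}=L_p(\vol_D^\iota,\vol_D^\kappa)$. Then
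\begin{equation}\label{flux}
L_p(f\vol_D^\iota,h\vol_D^\kappa)=\ell_{\iota\kappa}\int_Df\int_Dh .
\end{equation}
Indeed, if $\int f=0$, then $f\vol_D^\iota$ has a primitive supported in $\Theta_\iota$ and pulled back from the disc. Its wedge product with $h\vol_D^\kappa$ vanishes, even when $\iota=\kappa$. The same holds if $\int h=0$. Concentrating $f$ and $h$ near points shows that, up to a sign convention, $\ell_{\iota\kappa}$ is the linking number of the two cores. If $\iota=\kappa$, it is that of two parallel copies of the core.

\begin{lem}\label{links}
The integers $\ell_{\iota\kappa}$, $\iota\neq\kappa$, can be prescribed arbitrarily subject to the symmetry \eqref{sym}, with $\ell_{\iota\iota}=0$ whenever it is defined.
\end{lem}
\begin{proof}
Start with standard framed spheres in disjoint balls. If $q_\iota+q_\kappa=n-1$, push a finger of the sphere $\iota$ along an arc and once across the sphere $\kappa$. All the spheres have codimension at least~2, so the arc can avoid them and the crossing can have either sign. The move changes $\ell_{\iota\kappa}$ by $\pm1$ and leaves the other pairs unchanged. It is an isotopy of the sphere $\iota$ taken alone. Carrying the framing along therefore preserves $\ell_{\iota\iota}=0$.
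\end{proof}

Let $v>0$ and graph forms $\E,\E'$ depend continuously on $s$, and put $\nu=v/(N+1)$.

\begin{defi}
An \emph{$\eps$-reservoir} with data $(v,\E,\E')$ is a compact connected smooth domain $U\subset\R^n$ with a diagonal family $w$, self-dual if $\E=\E'$, such that:
\begin{itemize}
\item[(R1)] $w$ has type $(\nu,\E)$ and $w^*$ has type $(\nu,\E')$ up to $\eps$, and $|V(w)-v|\leq\eps v$.
\item[(R2)] Let $1\leq p\leq\frac{n-1}2$, let $\theta$ be a $p$-form on $\R^n$ with $\theta,d\theta\in L^2_{\rm loc}$, and let $\eta$ be a closed $(n-p)$-form on $\R^n$ supported in $U$. If $n=2p+1$, assume also that $d\theta$ is supported in $U$. Then
\[
\Big|\int\theta\wedge\eta\Big|\leq\eps\,\|d\theta\|_{w,U}\,\|\eta\|_{w^*,U},
\]
and the same holds with $w$ and $w^*$ exchanged.
\end{itemize}
\end{defi}

\subsection{Spectral convergence}
Choose open balls $\Omega_0\simeq\R^n$ and $\Omega_1$ with disjoint closures in the interior of $M$. Place an $\eps$-reservoir $U$ in $\Omega_0$ and a link, possibly empty, in $\Omega_1$. Let $c_\iota,c'_\iota\geq0$ depend continuously on $s$. For $T>1$, extend $w$ to $M$ as follows. Outside $U$, take $T^{k-n/2}$ times the reference weight in degree $k$. Then, on each tube $\Theta_\iota$,
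\begin{itemize}
\item multiply the coefficient of the component $\vol_S^\iota$ by $1+T^{1/2}c_\iota$;
\item divide the coefficient of the component $\vol_D^\iota$ by $1+T^{1/2}c'_\iota$.
\end{itemize}
This weight is diagonal. Its dual has the same description, with $c$ and $c'$ exchanged. In particular, $w$ is self-dual if $\E=\E'$ and $c=c'$.

\begin{theo}\label{fill}
For $T$ large enough, the following hold on $M$.
\begin{enumerate}
\item The family $w$ satisfies \textup{(R1)} with $2\eps$ in place of $\eps$.
\item Let $1\leq p\leq n-2$. There are linear forms $A_\iota$ on $\X^{p+1}$ (for $q_\iota=n-1-p$) and $B_\kappa$ on $\X_0^{n-p}$ (for $q_\kappa=p$), independent of $s$, such that
\[
\Big\|L_p-\sum\ell_{\iota\kappa}A_\iota\otimes B_\kappa\Big\|\leq2\eps .
\]
Their Gram matrices are $\operatorname{diag}(c'_\iota+T^{-1/2})$ and $\operatorname{diag}(c_\kappa+T^{-1/2})$. If $n=2p+1$, then $A_\iota$ and $B_\iota$ coincide on $\X_0^{p+1}$.
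\end{enumerate}
\end{theo}
\begin{proof}
1. Extend $\Psi$ linearly to Lipschitz functions on $M$ that are constant on $\Omega_1$, keeping $\Psi\one=1$, and let $\pi u=\pi(u|_U)$. The contributions of $M\setminus U$ to $V(w)$, $\|\Psi x\|_w^2$ and $\|d\Psi x\|_w^2$ are respectively $O(T^{-n/2})$, $O(T^{-n/2})|x|^2$ and $O(T^{1-n/2})\E(x)$. The map $u\mapsto u-\Psi\pi u$ kills constants, and the weight on 1-forms is everywhere at least $T^{1-n/2}$ times the reference weight. Hence
\[
\|u-\Psi\pi u\|^2_{w,M\setminus U}\leq CT^{-n/2}\|du\|^2\leq CT^{-1}\|du\|_w^2 .
\]
The same argument applies to $w^*$.

2. Put $\alpha=\frac{n-1}2-p$ and use the rescaled norms
\[
|\omega|_T^2=T^{\alpha}\|\omega\|_w^2,\qquad|\eta|_T^2=T^{-\alpha}\|\eta\|^2_{w^*}.
\]
This does not change the norm of a bilinear form. Outside $U$, every coefficient of these norms is at least $T^{1/2}$, with the following exceptions. The component $\vol_D^\iota$ of $\omega$ has coefficient $(c'_\iota+T^{-1/2})^{-1}$, and the component $\vol_D^\kappa$ of $\eta$ has coefficient $(c_\kappa+T^{-1/2})^{-1}$.

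Let $\hat A_\iota(\omega)$ and $\hat B_\kappa(\eta)$ be the integrals of these components over their tubes. For $|\cdot|_T$ their Gram matrices are the stated ones. Indeed, Cauchy--Schwarz gives the upper bound, and combinations of the forms $\vol_D$ attain it. We take $A_\iota=T^{-\alpha/2}\hat A_\iota$ and $B_\kappa=T^{\alpha/2}\hat B_\kappa$.

Let $\mathcal R=L_p-\sum\ell_{\iota\kappa}\hat A_\iota\otimes\hat B_\kappa$, a compact form independent of $T$ and $s$. Consider sequences $T_j\to\infty$, $s_j\to s$ and $|\omega_j|_{T_j},|\eta_j|_{T_j}\leq1$. It suffices to prove that $\limsup|\mathcal R(\omega_j,\eta_j)|\leq\eps$, and we may pass to subsequences.

Suppose that a weak limit $\omega$ of the $\omega_j$ exists. It vanishes outside $U$ and the tubes. On a tube it is a closed multiple of $\vol_D$, so its coefficient depends only on the disc variable. Thus $\omega=\omega_U+\omega_\Theta$, where $\omega_U$ is closed and supported in $U$, and $\omega_\Theta$ is a sum of forms $f\vol_D^\iota$. Weak limits of forms equal to $\eta_j$ outside $U$ decompose likewise. Forms supported in $\Omega_0$ do not link with forms supported in $\Omega_1$. With \eqref{flux}, this gives
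\begin{equation}\label{limit}
\mathcal R(\omega,\eta)=L_p(\omega_U,\eta_U)
\end{equation}
for such limits.

If $\alpha=0$, both sequences are bounded in $L^2$. Their weak limits satisfy $\|\omega_U\|_w\leq1$ and $\|\eta_U\|_{w^*}\leq1$. Compactness, \eqref{limit} and (R2) give the result.

If $\alpha>0$, then $\omega_j$ is bounded and $\|\omega_j\|_{w,U}\leq T_j^{-\alpha/2}$, so $\omega_U=0$. The sequence $\eta_j$ is bounded outside $U$. On an outer collar of $\partial U$ it has bounded primitives. Reflect these across $\partial U$, cut them off inside $U$, and differentiate. We obtain closed forms $\eta'_j$, bounded in $L^2(M)$ and equal to $\eta_j$ outside $U$. The difference $\eta''_j=\eta_j-\eta'_j$ is closed and supported in $U$, so $\eta_j',\eta''_j\in\X_0^{n-p}$. By compactness and \eqref{limit}, $\mathcal R(\omega_j,\eta'_j)\to0$. By (R2),
\[
|\mathcal R(\omega_j,\eta''_j)|=|L_p(\omega_j,\eta''_j)|\leq\eps\,T_j^{-\alpha/2}\big(T_j^{\alpha/2}+C\big)\longrightarrow\eps .
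\]

If $\alpha<0$, exchange the roles of $(\omega,w)$ and $(\eta,w^*)$, and use (R2) in degree $n-1-p$. The boundary of $M$ plays no role, since forms are modified only inside $U$.
\end{proof}

\section{Construction of reservoirs}\label{s:res}
\begin{theo}\label{res}
For all $n\geq3$, all data $(v,\E,\E')$ and all $\eps>0$, there is an $\eps$-reservoir in $\R^n$.
\end{theo}

\subsection{Dimension 3}
We use the existence of expanders \cite{hlw06}: there are simple 3-regular graphs $X$, with arbitrarily large number $R$ of vertices, such that
\[
\sum_k(y_k-\bar y)^2\leq C\sum_{k\sim l}(y_k-y_l)^2
\]
for every function $y$ on the vertices, where $\bar y$ is its mean. In this subsection, constants $C$ do not depend on $R$.

Let $\Gamma$ be the Cartesian product of $X$ with the complete graph on $\{0,\dots,N\}$. It is $(N+3)$-regular, and its edge set $E$ has at most $CR$ elements. Thicken $\Gamma$ to an oriented Riemannian handlebody $U$. Each edge $e$ becomes a cylinder $H_e=D^2\times[0,1]$, with cross-section of area~1 and axial coordinate $t$. Each vertex $k$ becomes a copy $Y_k$ of a fixed 3-ball with $N+3$ cylindrical ends. Norms without a subscript refer to this metric.

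Let $P_i\subset U$ be the thickening of $X\times\{i\}$. Let $W_{ij}$ be the union of the $R$ cylinders joining $P_i$ to $P_j$. Define $w$ as $\rho_k$ times the Riemannian weight in degree $k$, where
\[
\begin{array}{llll}
\text{on }P_i:&\rho_0=\rho_3^{-1}=\nu/\Vol(P_i),&\rho_1=R^{-7/8},&\rho_2^{-1}=R^{-7/8};\\[2pt]
\text{on }W_{ij}:&\rho_0=\rho_3^{-1}=R^{-2},&\rho_1=\nu\gamma_{ij}/R,&\rho_2^{-1}=\nu\gamma'_{ij}/R .
\end{array}
\]
Here $\gamma_{ij}$ and $\gamma'_{ij}$ are the coefficients of $\E$ and $\E'$. Passing to $w^*$ exchanges them.

\begin{lem}
Condition \textup{(R1)} holds for large $R$.
\end{lem}
\begin{proof}
We have $V(w)=v+O(R^{-1})$. Let $\Psi x$ be equal to $x_i$ on $P_i$ and affine in $t$ on the cylinders of $W_{ij}$. Let $\pi_iu$ be the mean of $u$ on $P_i$. Then
\[
\|\Psi x\|_w^2=(\nu+O(R^{-1}))|x|^2,\qquad\|d\Psi x\|_w^2=\nu\E(x).
\]
Apply the expander inequality to the means of $u$ on the balls $Y_k$, and combine it with the Poincar\'e and trace inequalities on the sets $Y_k\cup H_{kl}\cup Y_l$. If $F_i$ is the union of the discs along which $P_i$ meets the $W_{ij}$, we get
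\begin{equation}\label{poinc}
\frac1R\int_{P_i}|u-\pi_iu|^2+\frac1R\int_{F_i}|u-\pi_iu|^2\leq\frac CR\int_{P_i}|du|^2\leq CR^{-1/8}\|du\|_w^2 .
\end{equation}
Integrating $\partial_tu$ over $W_{ij}$ now gives
\[
|\pi_iu-\pi_ju|\leq\Big(\frac1R\int_{W_{ij}}|du|^2\Big)^{1/2}+CR^{-1/16}\|du\|_w .
\]
Hence $(\nu\E(\pi u))^{1/2}\leq(1+CR^{-1/16})\|du\|_w$, which completes (T2). On $P_i$, (T3) follows from \eqref{poinc}. On $W_{ij}$, integration along the cylinders gives
\[
\int_{W_{ij}}|u-\Psi\pi u|^2\leq C\Big(\int_{W_{ij}}|du|^2+\int_{F_i}|u-\pi_iu|^2+R|\pi_iu-\pi_ju|^2\Big)\leq CR\|du\|_w^2,
\]
and $\rho_0=R^{-2}$ there. The proof for $w^*$ is identical.
\end{proof}

It remains to choose the embedding of $U$. Any exponent smaller than $1$ in the next lemma would serve, after adjusting $\rho_1$ and $\rho_2$.

\begin{lem}\label{helicity}
There is an embedding $U\subset\R^3$ such that
\[
|L_1(\omega,\eta)|\leq CR^{3/4}\|\omega\|\,\|\eta\|
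\]
for all closed $2$-forms $\omega,\eta$ on $\R^3$ supported in $U$.
\end{lem}
\begin{proof}
\emph{Step 1: bounded primitives.} Every closed 2-form $\omega$ on $U$ has a primitive $\theta_\omega$ on $U$ with $\|\theta_\omega\|\leq C\|\omega\|$. To see this, note that $Y_k$ together with its adjacent cylinders is a fixed Lipschitz ball. On it we choose a primitive $\theta_k$ with controlled norm. On $H_e$, for $e=kl$, write $\theta_k-\theta_l=df_e$ with $f_e$ of mean zero. Take $\theta_\omega=\theta_k$ on $Y_k$ and $\theta_\omega=\theta_l+d(\chi f_e)$ on $H_e$, where $\chi(t)$ equals $1$ near $Y_k$ and $0$ near $Y_l$. The bound follows from the Poincar\'e inequality on $H_e$.

\emph{Step 2: reduction to a matrix.} Fix an orientation-preserving embedding of $U$. The space $\mathcal Z$ of closed 2-forms on $\R^3$ supported in $U$ does not depend on the embedding. Define the flux $\Phi:\mathcal Z\to\R^E$ by $\Phi_e(\omega)=\int_{H_e}dt\wedge\omega$, so that $|\Phi(\omega)|\leq\|\omega\|$.

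The closed forms $1_{H_e}dt$ generate $H^1(U)$. So if $\Phi(\eta)=0$, then $\eta$ pairs to zero with every closed 1-form on $U$, and
\[
L_1(\omega,\eta)=\int_U\theta_\omega\wedge\eta .
\]
This number is independent of the embedding and is at most $C\|\omega\|\|\eta\|$ in absolute value. Split $\mathcal Z$ orthogonally into $\ker\Phi$ and its complement. Since $L_1$ is symmetric, we obtain
\begin{equation}\label{split}
L_1(\omega,\eta)=\Phi(\omega)^T\Lambda\,\Phi(\eta)+L'(\omega,\eta),
\end{equation}
where $\Lambda$ is a real symmetric matrix indexed by $E$, and $L'$ is independent of the embedding and has norm at most $C$.

\emph{Step 3: changing the embedding.} Push a segment of $H_e$ along an arc in $\R^3\setminus U$ and once across a segment of $H_{e'}$, using two disjoint segments if $e=e'$. Consider two disjoint closed curves in $U$ that run through the cylinders along parallel lines, with algebraic multiplicities $x,y\in\Z^E$. Their linking number changes by $\pm(x_ey_{e'}+x_{e'}y_e)$, and either sign can be obtained.

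By \eqref{split}, the change in $L_1$ depends only on the fluxes. It can therefore be computed on forms dual to such curves, for which $L_1$ is the linking number. By repeating the move, we can replace $\Lambda$ with $\Lambda+Z$ for any symmetric matrix $Z$ with even integer entries. Lemma~\ref{round} gives a choice with $\|\Lambda+Z\|\leq4|E|^{3/4}$.
\end{proof}

For large $R$, both $w$ and $w^*$ are at least $R^{7/8}$ times the Riemannian weight on 2-forms. Lemma~\ref{helicity} then gives (R2) with constant $CR^{-1/8}$. This proves Theorem~\ref{res} for $n=3$.

\subsection{Induction on the dimension}\label{ind}
Let $n\geq4$, and choose $\delta>0$ and then $\eps'>0$, both small. Apply Theorem~\ref{fill} to $S^{n-1}$, with the empty link and an $\eps'$-reservoir with data $(v/\delta,\E,\E')$. We obtain a diagonal family $\bar w$ on $S^{n-1}$ that satisfies (R1) up to $2\eps'$ and has $\|L_p\|\leq2\eps'$ for $1\leq p\leq n-3$. By \eqref{sym}, the same bound holds for $\bar w^*$.

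Embed $U=S^{n-1}\times[0,\delta]$ in $\R^n$ as an annulus. Complete the coframes with $e^n=dt$ and put $w_I=w_{I\cup\{n\}}=\bar w_I$. Then $w^*$ is obtained from $\bar w^*$ in the same way, and $V(w)=\delta V(\bar w)$. Pull $\Psi$ back to $U$, and apply $\pi$ to the mean $\bar u$ of $u$ over $t$. Since $\|d\bar u\|_w\leq\|du\|_w$ and $\|u-\bar u\|_w\leq\delta\|du\|_w$, condition (R1) holds up to $2\eps'+\delta$.

For (R2), let $1\leq p\leq\frac{n-1}2$, so that $p\leq n-3$. On $U$, write $d\theta=\omega_1(t)+dt\wedge\omega_2(t)$. The mean $\bar\omega$ of $\omega_1$ over $t$ is exact on $S^{n-1}$. By \eqref{prim}, it has a primitive $\bar\theta$ with $\|\bar\theta\|_{\bar w}\leq2\eps'\|\bar\omega\|_{\bar w}$. The form
\[
\theta'(t)=\bar\theta+\frac1\delta\int_0^\delta\Big(\int_{t'}^t\omega_2(t'')\,dt''\Big)dt'
\]
satisfies $d\theta'=d\theta$ on $U$ and $\|\theta'\|_w\leq(2\eps'+\delta)\|d\theta\|_{w,U}$. Since $H^p(U)=0$, we have $\theta-\theta'=d\beta$ on $U$, where $\beta$ is of class $H^1$ and so extends to $\R^n$. For $\eta$ closed and supported in $U$, it follows that $\int\theta\wedge\eta=\int_U\theta'\wedge\eta$. This gives (R2) with constant $2\eps'+\delta$. The same argument applies to $w^*$, and Theorem~\ref{res} is proved. \qed

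\section{Application to multiplicity}\label{s:mult}
\subsection{Stability}
The following lemma adapts the argument of \cite{cdv88} to our models. For each degree $p$ under consideration, let $\mathcal Q_p$ be a closed ball of positive definite $N\times N$ matrices centred at $Q^0_p$. Let $\mathcal V\subset(0,\infty)$ be a compact interval centred at $V$. The parameter is now
\[
s=(v,(Q_p)_p)\in\mathcal P=\mathcal V\times\prod_p\mathcal Q_p .
\]

\begin{lem}\label{stab}
There is $\eps>0$, depending only on $\mathcal P$, with the following property. Let $(g,\varphi)$ be a continuous family of smooth pairs with $|\Vol(M,g)-v|<\eps$. Suppose that, in each degree $p$ under consideration, it is an $\eps$-model of a matrix $\m_p(Q_p)$ of one of two kinds:
\begin{itemize}
\item[(i)] $\m_p(Q)=Q^{1/2}$, with $J=\Id$;
\item[(ii)] $\m_p(Q)=Q^{1/2}JQ^{1/2}$, where $M$ is closed, $\varphi=0$, $n=2p+1$, $A=B$ and $J^T=(-1)^{p+1}J$.
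\end{itemize}
Then for some $s$ the volume is $V$ and, for each $p$, the $N$ largest singular values of $L_p$ are those of $\m_p(Q^0_p)$. In case \textup{(ii)}, the restriction of $L_p$ to the corresponding subspace is orthogonally equivalent to $\m_p(Q_p^0)$.
\end{lem}
\begin{proof}
Fix $p$ and drop it from the notation. The Hilbert spaces attached to different values of $s$ are identified continuously by the square roots of the operators comparing their norms. For small $\eps$, $G$ and $G'$ are invertible, and $\mathsf A=A^*G^{-1/2}$ and $\mathsf B=B^*G'^{-1/2}$ are isometric embeddings of $\R^N$. As an operator, $L$ satisfies
\[
\|L-\mathsf A\,\m(Q)\,\mathsf B^*\|<2\eps .
\]
The spectral projectors $\Pi$ of $LL^*$ and $\Pi'$ of $L^*L$ for their $N$ largest eigenvalues are therefore continuous in $s$. They lie within $O(\eps)$ of $\mathsf A\mathsf A^*$ and $\mathsf B\mathsf B^*$. Put
\[
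\tilde{\mathsf A}=\Pi\mathsf A(\mathsf A^*\Pi\mathsf A)^{-1/2},\qquad\tilde{\mathsf B}=\Pi'\mathsf B(\mathsf B^*\Pi'\mathsf B)^{-1/2},\qquad\tilde\m=\tilde{\mathsf A}^*L\tilde{\mathsf B}.
\]
The matrix $\tilde\m$ is continuous in $s$ and equals $\m(Q)+O(\eps)$. Its singular values are exactly the $N$ largest singular values of $L$.

In case (i), put $\tilde Q=\tilde\m\tilde\m^T$. In case (ii), we have $\tilde{\mathsf A}=\tilde{\mathsf B}$, so $\tilde\m$ has the same symmetry as $J$. The matrix $S=Q^{-1/2}\tilde\m Q^{-1/2}J^{-1}$ is $\Id+O(\eps)$ and satisfies $SJ=JS^T$. Its square root $h$, defined by the power series, satisfies $hJ=Jh^T$. Hence
\[
\tilde\m=(Q^{1/2}h)\,J\,(Q^{1/2}h)^T .
\]
Put $\tilde Q=h^TQh$. The polar decomposition of $Q^{1/2}h$ shows that $\tilde\m$ is orthogonally conjugate to $\tilde Q^{1/2}J\tilde Q^{1/2}$.

In both cases, the map $F(s)=(\Vol(M,g),(\tilde Q_p)_p)$ is continuous and equals $s+O(\eps)$. Let $s_0$ be the centre of $\mathcal P$. For small $\eps$, the map $s\mapsto s_0+s-F(s)$ sends $\mathcal P$ into itself. By Brouwer's theorem it has a fixed point, and there $F(s)=s_0$.
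\end{proof}

By Proposition~\ref{char} and Theorem~\ref{lam}, it is now enough to find, for every $\eps>0$, a diagonal family with $V(w)=v+O(\eps)$ that is an $O(\eps)$-model of the appropriate matrices.

\subsection{Closed manifolds}
\begin{proof}[Proof of Theorem~\ref{th1}]
For $p=0$ and $p=n-1$, Lemma~\ref{graph} gives a graph form with eigenvalues $a_{p,k}$, and we let $Q_p^0$ be its inverse. If the balls $\mathcal Q_p$ are small, then $\E=Q_0^{-1}$ and $\E'=Q_{n-1}^{-1}$ are graph forms for all $s$.

For $1\leq p\leq n-2$, let $Q_p^0=\operatorname{diag}(1/a_{p,k})$. If $\mathcal Q_p$ is small, Lemma~\ref{cone} writes
\[
Q_p=\sum_\kappa\lambda_\kappa z_\kappa z_\kappa^T,
\]
with fixed vectors $z_\kappa\in\Z^N$ and positive continuous coefficients $\lambda_\kappa$. To the degree $p$ we attach the following tubes:
\begin{itemize}
\item $N$ tubes indexed by $i=1,\dots,N$, with $q_i=n-1-p$ and $(c_i,c'_i)=(0,1)$;
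\item one tube for each $\kappa$, with $q_\kappa=p$ and $(c_\kappa,c'_\kappa)=(\lambda_\kappa,0)$.
\end{itemize}
By Lemma~\ref{links}, we can arrange that $\ell_{i\kappa}$ is the $i$-th coordinate of $z_\kappa$ and that all other pairs of tubes are unlinked.

Apply Theorem~\ref{fill} to this link and to an $\eps$-reservoir with data $(v,\E,\E')$, given by Theorem~\ref{res}. In degree $p$, take $A=(A_i)_i$, $B=\sum_\kappa z_\kappa B_\kappa$ and $J=\Id$. As $T\to\infty$, we have $G\to\Id$ and $G'\to Q_p$.

The sum in Theorem~\ref{fill} is $A^TB$ plus terms coming from the tubes attached to the degree $n-1-p$, with their roles reversed. The constants $c'$ and $c$ that govern those terms are zero, so the terms have norm $O(T^{-1/2})$. For large $T$, the family $w$ is thus a $3\eps$-model of $Q_p^{1/2}$. The degrees $0$ and $n-1$ are given by Lemma~\ref{deg0}. We conclude with Theorem~\ref{lam} and Lemma~\ref{stab}.
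\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
We consider only the degrees $p\leq\frac{n-1}2$, and we make $w$ self-dual so that Theorem~\ref{lam} gives $\varphi=0$. Take $\E'=\E=Q_0^{-1}$. For $1\leq p<\frac{n-1}2$, use the same tubes as above, with $c_i=c_i'=1$ and $c_\kappa=c'_\kappa=\lambda_\kappa$. The sum in Theorem~\ref{fill} is then exactly $A^TB$, and we again get a model of $Q_p^{1/2}$.

There remains the degree $m$ when $n=2m+1$. Let $Q_m^0=\operatorname{diag}(a_{m,k}^{-1/2})$. If $m$ is odd, let $J$ be the diagonal matrix of the prescribed signs. If $m$ is even, we may assume $N$ even by repeating the last term of each sequence, and we let $J$ be block diagonal with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. In both cases $J$ commutes with $Q^0_m$. So $(Q_m^0)^{1/2}J(Q_m^0)^{1/2}$ has the required singular values, and the required signs when $m$ is odd.

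Write $Q_m=\sum_\iota\lambda_\iota z_\iota z_\iota^T$ by Lemma~\ref{cone}. Repeating each vector many times and dividing its coefficient accordingly, we can assume that $\lambda_\iota|z_\iota|^2<\eps$ for all $\iota$. Take one tube for each $\iota$, with $q_\iota=m$ and $c_\iota=c'_\iota=\lambda_\iota$. By Lemma~\ref{links}, we can arrange that
\[
\ell_{\iota\kappa}=z_\iota^TJz_\kappa\quad(\iota\neq\kappa),\qquad\ell_{\iota\iota}=0.
\]
With $A=B=\sum_\iota z_\iota A_\iota$, we have $G=G'\to Q_m$ as $T\to\infty$, and
\[
\sum\ell_{\iota\kappa}A_\iota\otimes A_\kappa=A^TJA-\sum_\iota(z_\iota^TJz_\iota)\,A_\iota\otimes A_\iota .
\]
The $A_\iota$ are orthogonal, so the last sum has norm at most $\max_\iota|z_\iota|^2(\lambda_\iota+T^{-1/2})$. This is less than $\eps$ for large $T$. Thus $w$ is a $3\eps$-model of $Q_m^{1/2}JQ_m^{1/2}$, and case (ii) of Lemma~\ref{stab} applies in degree $m$.
\end{proof}

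\subsection{Manifolds with boundary}
\begin{proof}[Proof of Theorem~\ref{th3}]
In the proof of Theorem~\ref{th1}, closedness was used only for the degree $n-1$. This settles the case $n=3$. For $n\geq4$ we keep the same link and make three changes.

\emph{The reservoir.} Use the annulus of \S\ref{ind}, with a fixed graph form $\E'$ so large that $\|\E'^{-1/2}\|<\eps/4$, and with $\delta<\eps/4$. For small $\eps'$, Lemma~\ref{deg0} gives $\|L_{n-2}\|<\eps/2$ on $S^{n-1}$. Since $H^{n-2}(U)=0$, the argument of \S\ref{ind} now proves the inequality of (R2), for $w$, in all degrees $1\leq p\leq n-2$.

\emph{The exterior weight.} Replace $T^{k-n/2}$ by $T^{k-n+1/2}$. The proof of part~2 of Theorem~\ref{fill} applies with $\alpha=n-1-p$, which is positive for every $p\leq n-2$. The proof of part~1 applies to $w$ and to the volume. We thus keep our models in the degrees $p\leq n-2$. Outside $U$, the dual weight is now $T^{-1/2}$ times the reference weight on functions, and at least $T^{1/2}$ times the reference weight on 1-forms.

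\emph{The degree $n-1$.} Here $L_{n-1}(\omega,du)=\pm\int u\,\omega$, where $u\in H_0^1(M)$ and $\omega$ is any $n$-form. Consider on $\R^N$ the forms $\E_D(x)=\E''(0,x)$, where $\E''$ is a graph form with coefficients $\gamma_{ij}$. They make up an open set of matrices. One of them has eigenvalues $a_{n-1,k}$: add $a_{n-1,1}\Id$ to a graph form on $N$ vertices whose nonzero eigenvalues are $a_{n-1,k}-a_{n-1,1}$, $k\geq2$ (Lemma~\ref{graph}). Let $Q^0_{n-1}$ be its inverse, and put $\E_D=Q_{n-1}^{-1}$.

Take a third ball $\Omega_2$, disjoint from $\Omega_0$ and $\Omega_1$, and let $P_0=M\setminus\Omega_2$. In $\Omega_2$, choose disjoint balls $P_1,\dots,P_N$ and, for $0\leq i<j\leq N$, disjoint cylinders $W_{ij}$ joining $P_i$ to $P_j$. Choose the reference metric so that these balls have volume~1 and the cylinders are products of length~1 and volume~1. On $\Omega_2$, redefine $w^*$ in degrees $0$ and $1$ as the reference weight multiplied by
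\[
(1,T^{1/2})\ \text{on }P_1,\dots,P_N,\qquad(T^{-1},\gamma_{ij})\ \text{on }W_{ij},\qquad(T^{-1},T^{-1/2})\ \text{elsewhere}.
\]
This changes $w$ only in degrees $n$ and $n-1$, and increases it in degree $n-1$. The Gram matrices of Theorem~\ref{fill} are unchanged and the norms of the remainders do not increase, so the other models persist. The contribution of $\Omega_2$ to $V(w)$ still tends to $0$.

Let $\Psi x$ be a Lipschitz function, linear in $x\in\R^N$, equal to $0$ on $P_0$ and to $x_i$ on $P_i$, and affine along the cylinders. Let $\pi_iu$ be the mean of $u$ on $P_i$ for $i\geq1$, and put $\pi_0u=0$. As $T\to\infty$,
\[
\|\Psi x\|^2_{w^*}\to|x|^2,\qquad\|d\Psi x\|^2_{w^*}\to\E_D(x).
\]
Now let $u\in H^1_0(M)$ with $\|du\|_{w^*}\leq1$. The Poincar\'e inequality shows that $u-\pi_iu$ is $O(T^{-1/4})$ in $H^1(P_i)$ for $i\geq1$. It also shows that $u$ is $O(T^{-1/4})$ in $H^1$ on the component of $P_0\setminus U$ that contains $\partial M$. Taking traces and integrating along the cylinders gives $\E_D(\pi u)\leq1+o(1)$. Integrating across the annulus gives $\|u\|_{w^*,U}\leq\delta+o(1)$.

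Finally, $u$ is bounded in $L^2(P_0)$ and is $O(T^{1/4})$ in $L^2(M)$. So the remaining regions contribute $o(1)$ to $\|u-\Psi\pi u\|_{w^*}$. We have obtained (T1)--(T3) up to $\eps$ for $w^*$ on $H^1_0(M)$, with $\nu=1$ and the form $\E_D$. The proof of Lemma~\ref{deg0}, with no projection on $\one^\perp$, shows that $w$ is an $O(\eps)$-model of $Q_{n-1}^{1/2}$ in degree $n-1$. We conclude as before.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
We prove here the three facts on matrices used above. The first combines randomized rounding with the moment method, and the last is due to Colin de Verdi\`ere \cite{cdv88}.

\begin{lem}\label{round}
For every real symmetric $r\times r$ matrix $\Lambda$, there is a symmetric matrix $Z$ with even integer entries such that $\|\Lambda+Z\|\leq4r^{3/4}$.
\end{lem}
\begin{proof}
For $i\leq j$, choose $Z_{ij}$ independently at random among the two even integers that surround $-\Lambda_{ij}$, with mean $-\Lambda_{ij}$. The entries of $Y=\Lambda+Z$ are centred and bounded by~2. In $\operatorname{tr}Y^4=\sum Y_{ij}Y_{jk}Y_{kl}Y_{li}$, the terms with four distinct indices have mean zero, and there are at most $6r^3$ other terms. Hence $\|Y\|^4\leq\operatorname{tr}Y^4\leq96r^3$ for some choice of $Z$.
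\end{proof}

\begin{lem}\label{cone}
Given a positive definite matrix $Q^0$, there are finitely many vectors $z_\kappa\in\Z^N$ and affine functions $\lambda_\kappa$, positive near $Q^0$, such that $Q=\sum_\kappa\lambda_\kappa(Q)z_\kappa z_\kappa^T$ for every symmetric matrix $Q$.
\end{lem}
\begin{proof}
The matrices $zz^T$, for $z=e_i$ and $z=e_i+e_j$ with $i<j$, form a basis of the symmetric matrices. Let $S$ be their sum. For small $t>0$, we can write $Q^0-tS=\sum_kx_kx_k^T$ with $x_k\neq0$. Replace the $x_k$ by nearby rational vectors $x'_k$, which are positive multiples of integer vectors. For $Q$ near $Q^0$, the matrix $Q-\sum_kx'_kx_k'^T$ is close to $tS$, so its coordinates in the basis are positive.
\end{proof}

\begin{lem}\label{graph}
Every sequence $0<a_1\leq\dots\leq a_N$ is the spectrum on $\one^\perp$ of a graph form.
\end{lem}
\begin{proof}
Let $\Pi_k$ be the orthogonal projector of $\R^{N+1}$ onto the vectors of sum zero supported in the first $N+2-k$ coordinates. With $a_0=0$, the matrix $\sum_{k=1}^N(a_k-a_{k-1})\Pi_k$ kills $\one$ and has the required eigenvalues on $\one^\perp$. Its off-diagonal entries are at most $-a_1/(N+1)$, so it is a graph form.
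\end{proof}

\end{document}
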